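\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\Z{\mathbb Z}
\def\P{\mathcal P}
\def\eps{\varepsilon}
\def\Id{\mathrm{Id}}
\def\dd{\,\mathrm d}

\begin{document}
\title{Birkhoff orders on countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37A30, 37A15; Secondary 37A35, 43A07}
\keywords{Countable group, order of type $\Z$, multiorder, F\o lner sequence, pointwise ergodic theorem, Shannon--McMillan--Breiman theorem.}

\begin{abstract}
We prove that every countably infinite group, amenable or not, carries an order of type $\Z$ along which Birkhoff's theorem holds: in every probability measure-preserving action, the uniform averages over the order intervals containing the unit converge almost everywhere to the ergodic mean. One order serves all actions, and no interval is skipped. The theorem holds in $L^1$ whenever the group has abelian subgroups of unbounded order, and in $L\log L$ for every group.

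For amenable groups the intervals are F\o lner sets and also satisfy the Shannon--McMillan--Breiman theorem. This yields a nested F\o lner sequence with $|F_n|=n$ along which both theorems hold. Lindenstrauss asked whether the $L^1$ pointwise ergodic theorem always holds along some F\o lner sequence of merely exponential growth. We obtain a positive answer for all countably infinite amenable groups outside a class of groups of finite exponent, of which we know no amenable member. For that class we obtain the answer in $L\log L$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: the problem and organization of the paper}

The usual order on the integers does two jobs in ergodic theory:
\begin{enumerate}[(1)]
\item its intervals $[0,n]$ form a F\o lner sequence growing by one element at a time,
\item along \emph{all} these intervals, and in \emph{all} measure-preserving actions, the theorems of Birkhoff and of Shannon--McMillan--Breiman hold.
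\end{enumerate}

Downarowicz, Oprocha, Wi\c{e}cek and Zhang \cite{DOWZ} carried property (1) over to every countable amenable group $G$. Their tool is a \emph{multiorder}, an invariant random order of type $\Z$, which refines a notion of Kieffer \cite{K}. A typical order drawn from a multiorder produces a nested F\o lner sequence with $|F_n|=n$ \cite[Corollary 2.8]{DOWZ}. Their results also give a weak form of (2). Once an action and a function are fixed, Birkhoff's theorem for the successor map of \cite[Theorem 3.5]{DOWZ} gives convergence along almost every order. However, the null set of orders depends on the action and on the function, so this does not produce even one order with property~(2).

The general pointwise theorems for amenable groups are due to Lindenstrauss \cite{L}, following work of Tempelman, Shulman, and Ornstein and Weiss \cite{OW}. They hold along \emph{tempered} F\o lner sequences. Such sequences always exist, but they can be very sparse: in the lamplighter group they must grow superexponentially. Lindenstrauss asked whether there is always a F\o lner sequence of exponential growth satisfying the pointwise ergodic theorem in $L^1$ (see \cite{L} and the discussion of tempered sequences in Nevo's survey \cite{N}). We have not found an answer in the literature. Note that an order with properties (1) and (2) gives such a sequence, with exactly $2^n$ elements in the $n$th set.

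Outside the amenable class, the pointwise theorems in the literature either use nonuniform weights or rely on the geometry or representation theory of particular groups (see \cite{N,BN}). For free groups, averages over spheres of even radius converge in $L^p$, $p>1$, by Nevo and Stein \cite{NS}, and in $L\log L$ by Bufetov \cite{Bu}. Tao \cite{T} showed that the $L^1$ theorem fails for spheres and for balls. Thus listing a free group by word length does not give Birkhoff's theorem.

In this paper we construct an order with properties (1) and (2) on every countably infinite amenable group, and an order satisfying Birkhoff's theorem on every countably infinite group. There is one reservation. If the abelian subgroups of $G$ have bounded order, as in a Tarski monster, we prove convergence in $L\log L$ instead of $L^1$.

\smallskip
Section 2 contains the definitions, the main results (Theorems \ref{main} and \ref{smb}) and their corollaries.

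\smallskip
The order is built in stages. At stage $k$ we list many disjoint translates $B_kc_1,B_kc_2,\dots$ of one finite \emph{block} $B_k$. Section 3 supplies both ingredients. The blocks are nearly invariant in the operator norm. In a nonamenable group we obtain them by Maurey's sampling method \cite{P}. The translates are chosen so that averaging along $c_1,c_2,\dots$ obeys a maximal inequality whose constant depends neither on the block nor on the number of translates. They come from an abelian subgroup when possible, and otherwise from Rota's alternating procedure \cite{R}.

\smallskip
In Section 4 we combine the maximal inequalities of widely separated stages. The argument is modelled on the covering method of Lindenstrauss \cite{L} and the localization principle of Naor and Tao \cite{NT}. For $G=\Z$, near invariance in the operator norm was used to select good subsequences by Bellow, Jones and Rosenblatt \cite{BJR} in $L^p$ and by LaVictoire \cite{LaV} in~$L^1$.

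\smallskip
Section 5 proves Theorem \ref{main}. Two demands seem to conflict. A stage must be much longer than the next block, so that the order in which that block is listed does not matter. On the other hand, a block should be nearly invariant under everything listed before it. The way out is to choose $B_{k+1}$ \emph{before} stage $k$ is listed, to ask for invariance under stage $k$ only from $B_{k+2}$, and to estimate the even and the odd stages separately.

\smallskip
Finally, Section 6 derives the Shannon--McMillan--Breiman theorem along the new order from the entropy formula for multiorders. The method is the sandwich argument of Algoet and Cover \cite{AC}, with a random past in place of the usual one.

\section{The concept of a Birkhoff order}

Throughout, $G$ is a countably infinite group with unit $e$. A \emph{system} is a measure-preserving action $(X,\mu,G)$ on a probability space. For $f\in L^1(\mu)$ we write $\bar f$ for the conditional expectation of $f$ given the invariant sets. For $g\in G$ and a finite nonempty $B\subset G$ let
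\[
U_gf(x)=f(gx),\qquad U_B=\frac1{|B|}\sum_{b\in B}U_b .
\]
Note that $U_cU_B=U_{Bc}$ and $U_BU_g=U_{gB}$. All norms without a subscript refer to~$L^2(\mu)$.

An order $\prec$ on $G$ is \emph{of type $\Z$} if $(G,\prec)$ is isomorphic to $(\Z,<)$. As in \cite{DOWZ}, we write $i\mapsto i^\prec$ for the isomorphism with $0^\prec=e$, and $[i,j]^\prec=\{i^\prec,\dots,j^\prec\}$. The letters $m,n$ in $[-m,n]^\prec$ denote nonnegative integers.

\begin{defn}
An order $\prec$ of type $\Z$ on $G$ is a \emph{Birkhoff order for $L^1$} (respectively \emph{for $L\log L$}) if, for every system and every $f$ in this class,
\[
\lim_{m+n\to\infty}\frac1{m+n+1}\sum_{i=-m}^nf(i^\prec x)=\bar f(x)\quad\text{for $\mu$-almost every }x.
\]
The order is \emph{F\o lner} if $|g[-m,n]^\prec\,\triangle\,[-m,n]^\prec|=o(m+n)$ for every $g\in G$.
\end{defn}

\begin{defn}
The group $G$ is \emph{exceptional} if the orders of its abelian subgroups are bounded.
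\end{defn}

\begin{rem}\label{exc}
An exceptional group has finite exponent. Its finite subgroups have bounded order too, because a finite $p$-group has a self-centralizing normal abelian subgroup. So it contains an infinite finitely generated group of finite exponent. In particular, groups with an element of infinite order and locally finite groups are not exceptional. By the known positive cases of the Burnside problem, neither are linear, elementary amenable or residually finite groups. We know of no exceptional amenable group.
\end{rem}

To treat both cases at once, we fix for the rest of the paper
\[
\Psi(t)=\begin{cases}t&\text{if $G$ is not exceptional},\\ t\log(3+t)&\text{if $G$ is exceptional},\end{cases}
\]
and let $L^\Psi=\{f:\int\Psi(|f|)\dd\mu<\infty\}$. This space is $L^1$ or $L\log L$, respectively. The function $\Psi$ is convex and increasing on $[0,\infty)$, and
\begin{equation}\label{psi}
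t\le\Psi(t)\le2t+t^2,\qquad \Psi(\lambda t)\le\lambda^2\Psi(t)\ \ (\lambda\ge1),\qquad \Psi(t)\le t^2\ \ (t\ge2).
\end{equation}

The following two theorems are proved in Sections 5 and 6.

\begin{thm}\label{main}
Every countably infinite group $G$ has a Birkhoff order $\prec$ for $L\log L$, which is a Birkhoff order for $L^1$ if $G$ is not exceptional. There is a constant $C_G$ such that for every system, every $f\in L^\Psi$ and every $\lambda>0$,
\begin{equation}\label{max}
\mu\Bigl\{\sup_{m,n}U_{[-m,n]^\prec}|f|>\lambda\Bigr\}\le C_G\int\Psi(|f|/\lambda)\dd\mu .
\end{equation}
If $G$ is amenable, the order can in addition be chosen F\o lner.
\end{thm}

For a finite partition $\P$ of $X$ and $D\subset G$ let $\P^D=\bigvee_{g\in D}g^{-1}(\P)$. For finite $F$, let $\P^F(x)$ be the atom of $\P^F$ containing $x$.

\begin{thm}\label{smb}
Let $G$ be amenable and let $\prec$ be a F\o lner order as in Theorem \ref{main}. For every system and every finite measurable partition $\P$, the limit
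\[
\lim_{m+n\to\infty}\frac{-\log\mu\bigl(\P^{[-m,n]^\prec}(x)\bigr)}{m+n+1}
\]
exists almost everywhere. It is an invariant function with integral $h(\mu,G,\P)$, and so it equals $h(\mu,G,\P)$ if the system is ergodic.
\end{thm}

Listing the group as $0^\prec,1^\prec,(-1)^\prec,2^\prec,(-2)^\prec,\dots$, we get two corollaries at once.

\begin{cor}
Every countably infinite group has an enumeration $g_1,g_2,\dots$, in which each element occurs exactly once, such that
\[
\frac1n\sum_{i=1}^nf(g_ix)\longrightarrow\bar f(x)\quad\text{almost everywhere}
\]
for every system and every $f\in L\log L$. Unless the group is exceptional, this holds for every $f\in L^1$.
\end{cor}

\begin{cor}\label{lind}
Every countably infinite amenable group has a F\o lner sequence $(F_n)$ such that
\begin{itemize}
\item $\{e\}=F_1\subset F_2\subset\cdots$, $\ \bigcup_nF_n=G$ and $|F_n|=n$,
\item the pointwise ergodic theorem holds along $(F_n)$ in $L\log L$, and in $L^1$ unless the group is exceptional,
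\item the Shannon--McMillan--Breiman theorem holds along $(F_n)$.
\end{itemize}
In particular, for nonexceptional groups the sequence $(F_{2^n})$ answers the question of Lindenstrauss.
\end{cor}

\section{Blocks and their translates}

\subsection{Nearly invariant blocks}
For finite nonempty sets $K,B\subset G$ let
\[
\Delta_K(B)=\sup\|U_B(U_g-\Id)\|,
\]
where the supremum is taken over $g\in K$ and over all systems. Since $U_BU_g=U_{gB}$,
\begin{equation}\label{fol}
\Delta_K(B)\le\max_{g\in K}\frac{|gB\,\triangle\,B|}{|B|}.
\end{equation}
So F\o lner sets make $\Delta_K$ small. The next lemma shows that amenability is not needed for this.

\begin{lem}\label{block}
For every finite nonempty $K\subset G$ and every $\eps>0$ there is a finite nonempty $B\subset G$ with $\Delta_K(B)\le\eps$.
\end{lem}

\begin{proof}
We may assume that $K=K^{-1}$. In any system, $Q=\frac12(\Id+U_K)$ is self-adjoint with spectrum in $[0,1]$, and
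\[
\sum_{g\in K}\|U_gv-v\|^2=4|K|\,\langle(\Id-Q)v,v\rangle .
\]
Apply this to $v=Q^nu$ and use $(1-t)t^{2n}\le\frac1{2n+1}$ on $[0,1]$. We get $\|(U_g-\Id)Q^n\|^2\le\frac{4|K|}{2n+1}$. After taking adjoints, we can fix $n$, independent of the system, so that $\|Q^n(U_g-\Id)\|\le\eps/4$ for all $g\in K$.

Fix an integer $r\ge(8/\eps)^2$ and any set $D\subset G$ with $r^2$ elements. Then $U_DQ^n=\sum_g\beta(g)U_g$, where $\beta$ is a finitely supported probability vector on $G$ which does not depend on the system. Its values are rational and at most $r^{-2}$.

Let $s_1,\dots,s_r$ be independent with law $\beta$. They are distinct with probability at least $1-\binom r2r^{-2}\ge\frac12$. By rationality, there is a list $S_1,\dots,S_q$ of $r$-element sets (with repetitions) whose empirical distribution is the law of $\{s_1,\dots,s_r\}$ conditioned on this event. Since $G$ is infinite, we can choose $d_1,\dots,d_q$ so that the sets $S_ld_l$ are pairwise disjoint. Let $B$ be their union. Then $U_B=\frac1q\sum_lU_{d_l}U_{S_l}$.

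Let $g\in K$, $\|u\|\le1$ and $v=(U_g-\Id)u$. The random vectors $U_{s_i}v$ are independent, have norm at most $2$, and have mean $U_DQ^nv$. Hence
\[
\|U_Bv\|\le\frac1q\sum_{l=1}^q\|U_{S_l}v\|\le2\,\mathbb E\Bigl\|\frac1r\sum_{i=1}^rU_{s_i}v\Bigr\|
\le2\Bigl(\|U_DQ^nv\|+\frac2{\sqrt r}\Bigr)\le\eps.\qedhere
\]
\end{proof}

\subsection{Admissible sequences}
For a finite sequence $c=(c_1,\dots,c_L)$ in $G$ and a function $h\ge0$ let
\[
M_ch=\max_{n\le L}\frac1n\sum_{i=1}^nU_{c_i}h .
\]

\begin{defn}
The sequence $c$ is \emph{$C$-admissible} if, for every system and every measurable $h\ge0$,
\[
\mu\{M_ch>1\}\le C\int\Psi(h)\dd\mu .
\]
It is \emph{$B$-separated} if the sets $Bc_1,\dots,Bc_L$ are pairwise disjoint.
\end{defn}

Both properties pass to initial segments. They also pass to the right translates $ct=(c_1t,\dots,c_Lt)$, because $M_{ct}h=U_tM_ch$. Separation means that $c_ic_j^{-1}\notin B^{-1}B$ for $i\ne j$.

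\begin{prop}\label{chain}
There is a constant $C$, depending only on $G$, such that for every finite nonempty $B\subset G$ and every $L$ there exists a $B$-separated $C$-admissible sequence of length $L$.
\end{prop}

\begin{proof}
We distinguish three cases.

\smallskip
\emph{Case 1: $G$ does not have finite exponent.} Let $K=B^{-1}B$ and $N=L|K|+1$. Choose $z$ of order larger than $LN$, possibly infinite. At most $|K|$ integers $t\in[1,LN]$ satisfy $z^t\in K$. Each of them has the form $qi$, with $1\le i\le L$, for at most $L$ values of $q$. So for some $q\in[1,N]$ we have $z^{qi}\notin K$ for all $1\le i\le L$. The sequence $c_i=z^{qi}$ is $B$-separated. It is $1$-admissible by the maximal ergodic theorem for the transformation $z^q$.

\smallskip
\emph{Case 2: $G$ has finite exponent and is not exceptional.} Then $G$ has arbitrarily large finite abelian subgroups of bounded exponent. So, for some prime $p$, it contains $(\Z/p\Z)^n$ for every $n$. Let $K=B^{-1}B$, take $n$ with $p^n\ge L$, and take a subgroup $A\cong(\Z/p\Z)^{n+|K|}$. For each nontrivial element of $K\cap A$ choose a hyperplane of $A$ which misses it. The intersection of these hyperplanes contains a chain of subgroups $A_0<\dots<A_n$ with $|A_j|=p^j$ and $A_n\cap K=\{e\}$.

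Let $c$ list $A_n$ so that every $A_j$ is an initial segment. Then $c$ is $B$-separated and $M_ch\le p\max_jU_{A_j}h$. The operators $U_{A_j}$ are conditional expectations with respect to decreasing sigma-algebras. By Doob's inequality, $c$ is $p$-admissible.

\smallskip
\emph{Case 3: $G$ is exceptional.} Among the abelian subgroups with infinite centralizer (the trivial subgroup is one) choose $A$ of the largest order, and let $H$ be its centralizer. Then $A$ is finite and central in $H$. By maximality, every $w\in H\setminus A$ has finite centralizer in $H$.

Let $K=B^{-1}B\cup A$. We choose $t_1,t_2,\ldots\in H$ inductively, and put
\[
D_0=\{e\},\qquad D_{j+1}=D_j\cup t_{j+1}D_j,\qquad \Gamma_j=D_j^{-1}t_{j+1}D_j .
\]
We require that
\begin{enumerate}[(i)]
\item $|D_j|=2^j$, and $a^{-1}a'\notin K$ for distinct $a,a'\in D_j$;
\item the map $(b,a,a')\mapsto ba^{-1}t_{j+1}a'$ is injective on $B\times D_j\times D_j$, and its image $B\Gamma_j$ is disjoint from $B\Gamma_i$ for $i<j$.
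\end{enumerate}
Suppose that $D_j$ satisfies (i). We claim that all but finitely many $t\in H$ can serve as $t_{j+1}$. Condition (i) for $D_{j+1}$ holds as soon as $t\notin D_jKD_j^{-1}$. The disjointness in (ii) also excludes only finitely many $t$. As for injectivity, consider an equation
\[
b_1a_1^{-1}ta_1'=b_2a_2^{-1}ta_2' .
\]
If $a_1'=a_2'$, then $a_2^{-1}a_1=b_2^{-1}b_1\in K$, so $a_1=a_2$ and $b_1=b_2$. If $a'_1\ne a'_2$, then $w=a_2'(a_1')^{-1}$ lies in $H\setminus A$, by (i) and because $A$ is central in $H$. The equation reads $twt^{-1}=a_2b_2^{-1}b_1a_1^{-1}$. Its solutions in $H$ lie in one coset of the finite centralizer of $w$. The claim follows.

Let $c$ list $\Gamma_0,\Gamma_1,\dots,\Gamma_{J-1}$ consecutively, with $J$ so large that the length is at least $L$. By (ii), $c$ is $B$-separated and $|\Gamma_j|=4^j$. If $c_n\in\Gamma_j$, then $n>4^j/3$, and so $|\Gamma_0|+\dots+|\Gamma_j|<4n$. Hence $M_ch\le4\max_{j<J}U_{\Gamma_j}h$. Define
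\[
R_jh(x)=4^{-j}\sum_{a,a'\in D_j}h(a^{-1}a'x).
\]
Keeping in $R_{j+1}$ only the pairs with $a\in D_j$ and $a'\in t_{j+1}D_j$, we see that $U_{\Gamma_j}h\le4R_{j+1}h$. Therefore
\begin{equation}\label{rota}
M_ch\le16\max_{j\le J}R_jh .
\end{equation}

We estimate the right-hand side by Rota's argument. We may assume that $h$ is integrable. Let $\omega=(\omega_1,\dots,\omega_J)$ be uniform in $\Omega=\prod_{j\le J}\{e,t_j\}$, so that $a_j=\omega_j\cdots\omega_1$ is uniform in $D_j$. On $X\times\Omega$, the sigma-algebras $\mathcal F_j$ generated by $(a_jx,\omega_{j+1},\dots,\omega_J)$ decrease. Since the action preserves $\mu$, the point $a_jx$ is independent of $\omega$. Thus, viewing $h$ as a function of the first coordinate,
\[
h_j:=\mathbb E(h\,|\,\mathcal F_j)=2^{-j}\sum_{a\in D_j}h(a^{-1}a_jx),\qquad\int h_j(x,\omega)\dd\omega=R_jh(x).
\]
By Doob's inequality, the function $h^*=\max_jh_j$ exceeds $t$ with probability at most $\frac2t\int_{\{h>t/2\}}h\dd\mu$. If $M_ch(x)>1$, then \eqref{rota} gives $\int(h^*(x,\omega)-\frac1{32})^+\dd\omega>\frac1{32}$. Consequently,
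\[
\mu\{M_ch>1\}\le32\int_{1/32}^\infty\frac2t\int_{\{h>t/2\}}h\dd\mu\dd t
=64\int h\log^+(64h)\dd\mu\le400\int\Psi(h)\dd\mu .
\]
So $c$ is $400$-admissible.
\end{proof}

\section{Maximal inequality for separated stages}

In this section we are given, for each $k\ge1$, a finite nonempty set $B_k\subset G$ and a $C$-admissible sequence $c^k=(c^k_1,\dots,c^k_{L_k})$. We are also given finite symmetric sets $W_1\subset W_2\subset\cdots$ with union $G$. We assume that $W_k$ contains $B_k$, all terms $c^k_i$ and all sets $B_kc^k_i$, and that
\begin{equation}\label{sep}
\Delta_{W_k}(B_{k+1})\le4^{-(k+1)}|W_k|^{-2}.
\end{equation}
Put
\[
V_kf=M_{c^k}(U_{B_k}|f|),\qquad T_kf=\max_{n\le L_k}\Bigl|\frac1n\sum_{i=1}^nU_{B_kc^k_i}f-\bar f\Bigr| .
\]

\begin{prop}\label{loc}
For every system and every $f\in L^\Psi$,
\begin{enumerate}[a)]
\item $\mu\{\sup_kV_kf>\lambda\}\le(28+20C)\int\Psi(|f|/\lambda)\dd\mu$ for every $\lambda>0$,
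\item $T_kf\to0$ almost everywhere.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of a)]
Let $f\ge0$ and $\theta=\int\Psi(f)\dd\mu$. By scaling and \eqref{psi}, it suffices to show that for every $\kappa$,
\begin{equation}\label{goal}
\mu\Bigl\{\max_{k\le\kappa}V_kf>2\Bigr\}\le(7+5C)\theta .
\end{equation}
Below, $k$ ranges over $1,\dots,\kappa$ and $w_k=|W_k|$.

\smallskip
\emph{Step 1: truncation.} Let $N_k=2^kw_k$, $f_k=f\mathbf 1_{\{f\le N_k\}}$ and $h_k=U_{B_k}f_k$. The set
\[
Z_k=\{x:f(gx)>N_k\text{ for some }g\in W_k\}
\]
has measure at most $w_k\theta/N_k=2^{-k}\theta$. Outside $Z_k$ we have $V_kf=M_{c^k}h_k$.

\smallskip
\emph{Step 2: selection.} Starting from $\Phi_{\kappa+1}=0$, define by downward induction
\[
Y_k=\{h_k>1\}\cap\{\Phi_{k+1}\le2\},\qquad\varphi_k=U_{B_k}^*\mathbf 1_{Y_k},\qquad\Phi_k=\Phi_{k+1}+\varphi_k .
\]
Here $U_{B_k}^*=U_{B_k^{-1}}$. So $0\le\varphi_k\le1$, and $\int\varphi_k\dd\mu=\mu(Y_k)\le\int h_k\dd\mu\le\theta$.

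Let $g\in W_k$ and $l>k$. The operator $(U_g-\Id)U_{B_l}^*$ is the adjoint of $U_{B_l}(U_{g^{-1}}-\Id)$. By \eqref{sep}, its norm is at most $4^{-l}w_k^{-2}$. Summing over $l$, we obtain
\[
\|U_g\Phi_{k+1}-\Phi_{k+1}\|\le4^{-k}w_k^{-2}\sqrt\theta .
\]
By Chebyshev's inequality, the set
\[
E_k=\{x:|\Phi_{k+1}(gx)-\Phi_{k+1}(x)|>1\text{ for some }g\in W_k\}
\]
has measure at most $16^{-k}w_k^{-3}\theta$. Since $\Psi(N_k)\le N_k^2=4^kw_k^2$, this gives
\begin{equation}\label{err}
\mu(E_k)\le\Psi(N_k)\,\mu(E_k)\le2^{-k}\theta .
\end{equation}

\smallskip
\emph{Step 3: bounded overlap.} We claim that $\sum_k\varphi_k\mathbf 1_{X\setminus E_k}\le4$. Fix $x$ and let $k$ be the least index contributing to the sum at $x$. Then $x\notin E_k$, and $b^{-1}x\in Y_k$ for some $b\in B_k$. Hence $\Phi_{k+1}(b^{-1}x)\le2$, and so $\Phi_{k+1}(x)\le3$. The sum is at most $\varphi_k(x)+\Phi_{k+1}(x)\le4$, as claimed.

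By Jensen's inequality, $\Psi(h_k)\le U_{B_k}\Psi(f_k)$. Using the claim and \eqref{err}, we get
\begin{equation}\label{key}
\sum_k\int_{Y_k}\Psi(h_k)\dd\mu\le\sum_k\int\varphi_k\Psi(f_k)\dd\mu\le4\theta+\sum_k\Psi(N_k)\mu(E_k)\le5\theta .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} On $Y_k$ we have $\Psi(h_k)>1$, so \eqref{key} gives
\[
\mu\{\Phi_1>1\}\le\int\Phi_1\dd\mu=\sum_k\mu(Y_k)\le5\theta .
\]
Thus the set $E=\{\Phi_1>1\}\cup\bigcup_k(Z_k\cup E_k)$ has measure at most $7\theta$. Let $x\notin E$. For all $k$ and $i$, the point $y=c^k_ix$ satisfies $\Phi_{k+1}(y)\le2$. So either $y\in Y_k$ or $h_k(y)\le1$. It follows that
\[
V_kf(x)=M_{c^k}h_k(x)\le1+M_{c^k}(h_k\mathbf 1_{Y_k})(x).
\]
By admissibility and \eqref{key},
\[
\sum_k\mu\{M_{c^k}(h_k\mathbf 1_{Y_k})>1\}\le C\sum_k\int_{Y_k}\Psi(h_k)\dd\mu\le5C\theta .
\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of b)]
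The operators $T_k$ are sublinear and vanish on invariant functions. Let $f=U_gu-u$ with $u$ bounded. Then $\bar f=0$ and $T_kf\le M_{c^k}|U_{B_k}f|$. For large $k$ we have $g\in W_{k-1}$, hence $\|U_{B_k}f\|\le4^{-k}\|u\|$. By admissibility and \eqref{psi}, $\sum_k\mu\{T_kf>\lambda\}<\infty$ for every $\lambda>0$. So b) holds on the linear span $\mathcal D$ of such functions and of the bounded invariant functions.

The space $\mathcal D$ is dense in $L^2$, since a function orthogonal to all $U_gu-u$ is invariant. Let $f\in L^\Psi$ and $\lambda>0$. By truncation, approximation in $L^2$ and \eqref{psi}, we can find $f'\in\mathcal D$ such that $r=f-f'$ has $\int\Psi(|r|/\lambda)\dd\mu$ as small as we like. Almost everywhere,
\[
\limsup_kT_kf\le\sup_kV_kr+|\bar r| .
\]
By a) and Markov's inequality, the right-hand side exceeds $2\lambda$ on a set of measure at most $(29+20C)\int\Psi(|r|/\lambda)\dd\mu$. This proves b).
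\end{proof}

\section{Construction of the order}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an enumeration $\gamma_1,\gamma_2,\dots$ of $G$, and let $C$ be the constant of Proposition \ref{chain}. We put $e$ at position $0$ and fill the positive and the negative positions outwards, in stages. Let $B_1=B_2=W_0=\{e\}$.

At the beginning of stage $k\ge1$, the sets $B_1,\dots,B_{k+1}$ and $W_{k-1}$ are known, and finitely many elements have been placed. We proceed as follows.
\begin{enumerate}[(1)]
\item Let $L_k=2^k|B_{k+1}|$. Choose a $B_k$-separated $C$-admissible sequence of length $L_k$. Take two right translates $c^{k,+}$ and $c^{k,-}$ of it such that the $2L_k$ \emph{blocks} $B_kc^{k,\pm}_i$ are pairwise disjoint and avoid all elements placed so far. This is possible because $G$ is infinite.
\item Place the blocks $B_kc_1^{k,+},\dots,B_kc_{L_k}^{k,+}$, one after another, at the next free positive positions. The order within a block is arbitrary. Do the same with $c^{k,-}$ on the negative side.
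\item Let $r_k$ be the first $\gamma_i$ not yet placed. Put it at the next free positive position.
\item Choose a finite symmetric set $W_k\supset W_{k-1}$ containing $\gamma_k$, the set $B_k$, all terms of $c^{k,\pm}$ and all blocks of this stage.
\item By Lemma \ref{block}, choose $B_{k+2}$ with
\[
\Delta_{W_k}(B_{k+2})\le4^{-(k+1)}|W_k|^{-2}.
\]
If $G$ is amenable, choose instead a F\o lner set for which the right-hand side of \eqref{fol}, with $K=W_k$, obeys this bound.
\end{enumerate}
By step (3), every element of $G$ is eventually placed. We obtain an order $\prec$ of type $\Z$.

For either sign, the odd stages satisfy the hypotheses of Section 4, and so do the even stages. Let $V_k^\pm$ and $T_k^\pm$ be the operators associated with $B_k$ and $c^{k,\pm}$, and let $V^\pm=\sup_kV_k^\pm$. By Proposition \ref{loc}, for every system and $f\in L^\Psi$,
\begin{equation}\label{both}
\mu\{V^\pm f>\lambda\}\le(56+40C)\int\Psi(|f|/\lambda)\dd\mu,\qquad T_k^\pm f\to0\ \text{ almost everywhere}.
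\end{equation}

It remains to pass from blocks to intervals. We may assume that $f\ge0$. Consider the interval $[1,n]^\prec$, and let $k=k(n)$ be the stage at which $n^\prec$ was placed. For $k\ge2$, the whole of stage $k-1$ precedes position $n$, so
\begin{equation}\label{small}
n\ge2^{k-1}|B_k| .
\end{equation}
This inequality is trivial for $k=1$.

Let $F_n'$ be the union of the blocks contained in $[1,n]^\prec$, and $F_n''$ the union of the blocks meeting $[1,n]^\prec$. These two sets differ by at most one block of stage $k$, and
\[
F_n'\subset[1,n]^\prec\subset F_n''\cup\{r_1,\dots,r_k\}.
\]
By \eqref{small}, $|F_n''|\le2n$, and both $|F_n'|/n$ and $|F_n''|/n$ tend to $1$.

Each of the two sets consists of the positive blocks of all stages before $k$ and an initial run of the positive blocks of stage $k$. So the average of $f$ over it is a convex combination of averages
\[
\frac1l\sum_{i=1}^lU_{B_jc_i^{j,+}}f\qquad(l\le L_j),
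\]
at most one for each stage $j\le k$. The weight of any fixed stage tends to $0$ as $n\to\infty$. By \eqref{both}, both $U_{F_n'}f$ and $U_{F_n''}f$ tend to $\bar f$ almost everywhere. They are also bounded by $V^+f$.

The element $r_j$ occupies a position larger than $2^j$. Hence the elements $r_j$ contribute to $U_{[1,n]^\prec}f$ at most
\[
\sum_j\min\bigl(\tfrac1n,2^{-j}\bigr)U_{r_j}f\le f^\sharp:=\sum_j2^{-j}U_{r_j}f .
\]
We have $\int f^\sharp\dd\mu=\int f\dd\mu$, and the left-hand side tends to $0$ wherever $f^\sharp$ is finite. Since $f\ge0$, we conclude that
\[
U_{[1,n]^\prec}f\to\bar f\ \text{ almost everywhere},\qquad\sup_nU_{[1,n]^\prec}f\le2V^+f+f^\sharp .
\]
The same argument, without the elements $r_j$, applies to $[-m,-1]^\prec$.

The average $U_{[-m,n]^\prec}f$ is the convex combination of $U_{[-m,-1]^\prec}f$, $f$ and $U_{[1,n]^\prec}f$ with weights proportional to $m$, $1$ and $n$. It therefore tends to $\bar f$ almost everywhere as $m+n\to\infty$. Inequality \eqref{max} follows from \eqref{both}, Markov's inequality and \eqref{psi}. As $L\log L\subset L^\Psi$ in both cases, this proves the first two assertions.

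Finally, let $G$ be amenable and $g\in G$. By step (5), $|gB_j\,\triangle\,B_j|/|B_j|\to0$, and this ratio is unchanged by right translations. Apart from $o(m+n)$ elements, $[-m,n]^\prec$ is a disjoint union of complete blocks from stages later than any prescribed one. Hence the order is F\o lner.
\end{proof}

\begin{rem}
For amenable $G$ only the F\o lner property of the blocks was used, and their internal order was arbitrary. By \cite[Theorem 2.5]{DOWZ}, the blocks can thus be taken to be long intervals of a typical order from any given multiorder, listed in that order.
\end{rem}

\section{Shannon--McMillan--Breiman theorem via multiorders}

Let $G$ be amenable. The group acts on its orders $\lhd$ of type $\Z$ by the rule $a\ g(\lhd)\ b\iff ag\lhd bg$. A multiorder is an invariant probability measure $\nu$ for this action. Write $D(\lhd)=\{g:g\lhd e\}$. We use two results of \cite{DOWZ}: a multiorder $\nu$ exists (Theorem 2.6 there), and for every system and finite partition $\P$,
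\begin{equation}\label{ent}
h(\mu,G,\P)=\int H(\mu,\P\,|\,\P^{D(\lhd)})\dd\nu(\lhd)
\end{equation}
(Corollary 4.8 there; for invariant random orders the formula goes back to \cite{K}).

Fix $\nu$, a system and $\P$. Let $\xi_g(x)\in\P$ be the atom containing $gx$, let $\xi_F=(\xi_g)_{g\in F}$, and let $I_F(x)=-\log\mu(\P^F(x))$. For $D\subset G$ let $i_D$ be the conditional information function of $\P$ given $\P^D$. Then $i_D(gx)$ is the conditional information of $\xi_g$ given $\P^{Dg}$. Note also that
\[
D(g(\lhd))\,g=\{a\in G:a\lhd g\}.
\]

We have the standard bound $\mu\{i_D>t\}\le|\P|\exp(-t)$, uniformly in $D$. If $D_s\uparrow D$, then $i_{D_s}\to i_D$ almost everywhere by the martingale theorem, and hence also in $L^1$. Fix finite sets $K_s\uparrow G$ and define
\[
J_s=\int i_{K_s\cap D(\lhd)}\dd\nu(\lhd),\qquad J=\int i_{D(\lhd)}\dd\nu(\lhd).
\]
Here we use the jointly measurable version $i_{D(\lhd)}=\liminf_si_{K_s\cap D(\lhd)}$. These functions are nonnegative and lie in $L^2\subset L^\Psi$. Moreover, $J_s\to J$ in $L^1$, and $\int J\dd\mu=h(\mu,G,\P)$ by \eqref{ent}.

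\begin{lem}\label{sand}
Let $F\subset G$ be finite and let $F_s=\{g\in F:K_sg\subset F\}$. Then
\begin{gather}
\int\exp\Bigl(\sum_{g\in F}U_gJ-I_F\Bigr)\dd\mu\le1,\label{low}\\
\int\exp\Bigl(I_F-\sum_{g\in F}U_gJ_s-|F\setminus F_s|\log|\P|\Bigr)\dd\mu\le1.\label{up}
\end{gather}
\end{lem}

\begin{proof}
Conditional distributions given null events are defined arbitrarily. Fix an order $\lhd$ and a finite set $E\supset F$. For a name $\alpha=(\alpha_g)_{g\in E}$ put
\[
p_g(\alpha)=\mu\bigl(\xi_g=\alpha_g\ \big|\ \xi_a=\alpha_a\text{ for all }a\in E\text{ with }a\lhd g\bigr).
\]
The law of $\xi_E$ is $\prod_{g\in E}p_g$. Therefore
\[
\int\frac{\mu(\P^F(x))}{\prod_{g\in F}p_g(\xi_E(x))}\dd\mu(x)\le\sum_\alpha\mu(\xi_F=\alpha_F)\prod_{g\in E\setminus F}p_g(\alpha)=1 .
\]
For the last equality, fix $\alpha_F$ and sum out the remaining coordinates in $\lhd$-decreasing order. Letting $E\uparrow G$ and applying Fatou's lemma, we obtain
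\[
\int\exp\Bigl(\sum_{g\in F}i_{D(g(\lhd))}(gx)-I_F(x)\Bigr)\dd\mu(x)\le1 .
\]
Now integrate over $\lhd$ and move this integral inside the exponential by Jensen's inequality. Since $\nu$ is invariant, we get \eqref{low}.

For \eqref{up}, fix $\lhd$ again and define, on names $\alpha$ indexed by $F$,
\[
q(\alpha)=|\P|^{-|F\setminus F_s|}\prod_{g\in F_s}\mu\bigl(\xi_g=\alpha_g\ \big|\ \xi_a=\alpha_a\text{ for all }a\in K_sg\text{ with }a\lhd g\bigr).
\]
Summing in $\lhd$-decreasing order shows that $q$ is a probability vector. Hence $\int q(\xi_F(x))/\mu(\P^F(x))\dd\mu(x)\le1$. In other words,
\[
\int\exp\Bigl(I_F(x)-\sum_{g\in F_s}i_{K_s\cap D(g(\lhd))}(gx)-|F\setminus F_s|\log|\P|\Bigr)\dd\mu(x)\le1 .
\]
Integrating over $\lhd$ as before and using $J_s\ge0$, we get \eqref{up}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smb}]
Let $F$ range over the intervals $[-m,n]^\prec$, and fix $s$ and $\eps>0$. By Markov's inequality, each of the exponents in Lemma \ref{sand} exceeds $\eps|F|$ on a set of measure at most $\exp(-\eps|F|)$. There are exactly $N$ such intervals of cardinality $N$. By the Borel--Cantelli lemma, at almost every point this happens for only finitely many $F$.

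The order is F\o lner, so $|F\setminus F_s|=o(|F|)$. Applying Theorem \ref{main} to $J$ and $J_s$, and letting $\eps\to0$, we obtain almost everywhere
\[
\bar J\le\liminf_{|F|\to\infty}\frac{I_F}{|F|}\le\limsup_{|F|\to\infty}\frac{I_F}{|F|}\le\bar J_s .
\]
Since $\bar J_s\to\bar J$ in $L^1$, the limit exists and equals $\bar J$. This function is invariant and has integral $h(\mu,G,\P)$.
\end{proof}

\begin{rem}
Two questions are left open. First, we do not know whether an exceptional group has a Birkhoff order for $L^1$. By Remark \ref{exc}, an amenable counterexample would contain an infinite finitely generated amenable group of finite exponent. Second, we have constructed individual orders, and we do not know whether every countable amenable group has a multiorder almost all of whose orders are Birkhoff.
\end{rem}

\end{document}
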